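# Hypersurfaces with good reduction are not Zariski dense: all number fields, all but finitely many dimensions and degrees

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $U_{n,d}$ be the $\mathbb Z$-scheme of smooth hypersurfaces of degree $d\ge3$ in $\mathbb P^{n+1}$, with $n\ge2$. The Lang–Vojta conjecture predicts that $U_{n,d}(\mathcal O_{K,S})$ is not Zariski dense, for any number field $K$ and finite set of places $S$.

**Previous results.**

- Lawrence and Venkatesh [LV, Thm. 10.1, Prop. 10.2] proved this for $K=\mathbb Q$, $n\ge n_0$ and $d\ge d_0(n)$. Their experiments suggest $n_0\approx60$.
- Ji [Ji] made this effective, again over $\mathbb Q$. He obtains some degree for each $n\ge2000$, and all $d>n\ge500000$.
- Baldi, Klingler and Ullmo [BKU] showed that, in the same range, the exceptional locus of positive period dimension lies in a proper closed subset independent of $S$.
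- Finiteness is known in a few cases that reduce to abelian varieties (see [JLo]).

For subvarieties of abelian varieties the method gives finiteness over all number fields [LS, KrM]. Those proofs twist by many torsion characters, which are not available in projective space.

**New results.**

**Theorem A.** *Suppose that $n\ge n_1$ and $d\ge d_1$ for some column of the table.*

| $n_1$ | 2 | 3 | 5 | 8 | 13 | 19 |
|---|---|---|---|---|---|---|
| $d_1$ | 50 | 18 | 9 | 6 | 5 | 3 |

*Then $U_{n,d}(\mathcal O_{K,S})$ is not Zariski dense, for every number field $K$ and every finite $S$.*

This covers all but 122 pairs $(n,d)$ with $n\ge2$ and $d\ge3$. It includes surfaces and threefolds of large degree, and cubics of large dimension. We do not treat the remaining pairs, and we do not prove finiteness.

Theorem A follows from a general criterion. Let $\pi:X\to Y$ be a smooth projective morphism over a number field $K\subset\mathbb C$. Assume $Y$ is smooth, quasi-projective and geometrically connected, and fix an integer $N\ge\dim Y\ge1$. We consider two kinds of local system $\mathbb V\subset R^w\pi_*\mathbb C$.

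- **Case (S).** The fibres are geometrically connected of dimension $w$. The system $\mathbb V$ is their primitive cohomology or, if they are ample divisors in a fixed smooth variety, their vanishing cohomology. The Zariski closure of monodromy contains the symplectic or special orthogonal group of the intersection form $\beta$.
- **Case (L).** $\mathbb V$ is an eigenspace of a finite-order automorphism of $X$ over $Y$. The Zariski closure of monodromy contains the special linear group.

Let $h^j=h^{j,w-j}(\mathbb V)$. Let $\ell$ be the difference between the largest and smallest $j$ with $h^j\ne0$.

**Theorem B.** *In case (S), suppose there is an integer $s>w/2$ such that $a=\sum_{j\ge s}h^j$ is positive and*
$$\sum_{w/2<j<s}h^j\ge2a,\qquad a\ge(6\ell-5)(\sqrt{2N}+1).$$
*In case (L), suppose there are integers $s>s'>t$ such that $a=\sum_{j\ge s}h^j$ and $b=\sum_{j<t}h^j$ are positive, both $\sum_{s'\le j<s}h^j$ and $\sum_{t\le j<s'}h^j$ are at least $a+b$, and*
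$$3ab-a^2-b^2\ge3(\ell-1)(a+b)\sqrt N+2N.$$
*Then the $S$-integral points of any model of $Y$, over any finite extension of $K$, are not Zariski dense.*

Four nonzero Hodge numbers can suffice here, whereas [LV, Thm. 10.1] needs the Hodge numbers to be widely spread. We do not claim that Theorem B formally contains that theorem.

**Corollary C.**

1. *In the range of Theorem A, $U_{n,d}(R)$ is not Zariski dense for any finitely generated integral domain $R$ of characteristic zero.*
2. *If also $n\ge3$ and $d\ge5$, there is a proper closed subset $\mathcal E\subset U_{n,d,\mathbb C}$ with the following property. For all $K\subset\mathbb C$ and $S$, the points of $U_{n,d}(\mathcal O_{K,S})$ outside $\mathcal E$ lie in finitely many $\mathrm{PGL}_{n+2}(\mathbb C)$-orbits.*
3. *Let $Z$ be a smooth projective geometrically connected variety of dimension at least $4$ over a number field, and let $L$ be ample. For $d\ge d_0(Z,L)$, the $S$-integral points on the space of smooth members of $|dL|$ are not Zariski dense over any number field.*

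**Method.** As in [LV], we bound the locus of Hodge filtrations compatible with a fixed semisimplified Galois representation. There are three new steps.

1. We choose $p$ so that crystalline Frobenius defines a grading opposite to the Hodge filtration. This uses Serre's Frobenius tori, whose relation with Hodge cocharacters is studied in [P].
2. We work at two complex conjugate places above $p$, and prove an approximate Hodge symmetry for Galois subrepresentations.
3. We attach to each filtration a triple of linear maps from its top part to its bottom part. We count such triples by the usual dimension count for quiver representations (cf. [Sc]). The large middle Hodge numbers drop out of this count.

## 2. Results used

**(F1) Faltings's lemma** [LV, Lemma 2.3]. Fix a prime $p$. As $y$ ranges over the $S$-integral points of $Y$, the semisimplifications of $H^w(X_{y,\bar K},\mathbb Q_p)$ fall into finitely many isomorphism classes.

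**(F2) Frobenius tori** (Serre [Se2]; see [P, §3]). Let $X_0/K$ be smooth and projective. Let $H_p$ be the Zariski closure of the Galois image on $H^w(X_{0,\bar K},\mathbb Q_p)^{ss}$. The rank of $H_p$ is independent of $p$. After a finite extension of $K$, the Frobenius eigenvalues generate a multiplicative group of exactly this rank at a set of places of density one.

**(F3) Crystalline comparison** (see [LV, §3]). Let $z$ be a place of good reduction with $K_z=\mathbb Q_p$, where $p$ is odd. The functor $D_z=D_{\rm cris}$ is an exact tensor functor from crystalline representations to filtered vector spaces with a linear automorphism $\varphi$. Each filtration step $F^jD_z$ is also exact.

The functor takes étale cohomology to de Rham cohomology, compatibly with pullbacks, cup products and Chern classes. On a residue disc, the Gauss–Manin connection identifies these spaces compatibly with $\varphi$. The characteristic polynomial of $\varphi$ on $H^w$ equals that of geometric Frobenius on prime-to-$p$ étale cohomology [KM].

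**(F4) Characters** [Se1, Ch. II–III]. Identify $\overline{\mathbb Q}_p$ with $\mathbb C$. A finitely ramified Hodge–Tate character of $G_K$ comes from an algebraic Hecke character. Hence, if it is pure of weight $w'$, its Hodge–Tate weights at complex conjugate embeddings of $K$ add up to $w'$. Our convention gives $\mathbb Q_p(-1)$ Hodge–Tate weight $1$.

**(F5) Ax–Schanuel** (Bakker–Tsimerman [BT1, BT2]; cf. [LV, Cor. 9.2]). Consider a polarizable integral variation of Hodge structure on $Y_{\mathbb C}$. Let $\check{\mathcal D}$ be the orbit of a Hodge flag under the connected complex algebraic monodromy group. Let $O\subset\check{\mathcal D}$ be a closed subvariety of codimension at least $\dim Y$. Then each irreducible component of the preimage of $O$ in the universal cover of $Y(\mathbb C)$ maps into a proper algebraic subvariety of $Y_{\mathbb C}$.

## 3. Set-up for Theorem B

Suppose that a set $\Sigma$ of $S$-integral points is Zariski dense. We may enlarge $K$ and $S$, so we assume that all the data have good models over $\mathcal O_{K,S}$. Since $Y$ is irreducible, we may replace $\Sigma$ by a dense subset on which any given finite-valued invariant is constant. We call this *shrinking* $\Sigma$.

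**The prime.** Apply (F1) at one auxiliary prime, which we add to $S$, and shrink $\Sigma$. The Frobenius characteristic polynomials on $H^w(X_y)$ outside $S$ are then independent of $y\in\Sigma$. By Chebotarev, the semisimplified $p$-adic representation is independent of $y$ for every $p$.

Enlarge $K$ as in (F2). Choose an odd prime $p$, away from $S$ and split completely in $K$, such that every place above $p$ lies in the density-one set of (F2). This is possible because the split primes that fail the last condition have density zero.

Identify $\overline{\mathbb Q}_p$ with $\mathbb C$, and use this field as coefficients throughout. The inclusion $K\subset\mathbb C$ and its complex conjugate define places $v$ and $\bar v$ above $p$, possibly equal. The two associated complex families are antiholomorphically homeomorphic. So the monodromy hypothesis holds for both, and the Hodge numbers are $h^j$ at $v$ and $h^{w-j}$ at $\bar v$.

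**Galois-stable flags.** Let $V_y$ be the Galois representation corresponding to $\mathbb V_y$. We choose a Galois-stable flag
$$0=V_{y,0}\subset V_{y,1}\subset\dots\subset V_{y,k}=V_y$$
with semisimple quotients $W_i=V_{y,i}/V_{y,i-1}$.

In case (L), take a composition series. In case (S), take a composition series of a maximal isotropic subrepresentation $I$, followed by the orthogonal complements. Then $V_{y,i}^\perp=V_{y,k-i}$. The middle quotient $I^\perp/I$, possibly zero, is semisimple because each of its irreducible subrepresentations is nondegenerate.

Shrink $\Sigma$ so that $k$ and the isomorphism classes of the $W_i$ are independent of $y$.

In case (S), the isomorphisms $\operatorname{gr}V_y\cong\operatorname{gr}V_{y'}$ can be chosen to preserve $\beta$. On dual pairs of quotients, use dual isomorphisms. On the middle quotient, the two forms differ by a self-adjoint equivariant automorphism $g$. Correct the isomorphism by a square root of $g$ that is a polynomial in $g$.

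**Period maps.** Shrink $\Sigma$ so that it lies in one residue disc at $v$ and in one at $\bar v$. Fix $z\in\{v,\bar v\}$. By (F3), the spaces $D_z(V_y)$ are identified with a single space $D$ carrying $\varphi$, and also $\beta$ in case (S).

The Hodge filtrations give points $F_y$ of the variety $\mathcal F_z$ of flags in $D$ of the appropriate dimensions. In case (S) we use self-dual flags, meaning $(F^j)^\perp=F^{w+1-j}$.

The next lemma is [LV, Lemma 9.3] in our setting.

**Lemma 1.** *A constructible set $O\subset\mathcal F_z$ that contains $F_y$ for all $y\in\Sigma$ has codimension less than $N$.*

*Proof.* We may assume $O$ is closed. Suppose its codimension is at least $N$. Let $\Phi$ be the period map on the compact residue disc in $Y(\mathbb Z_p)$, and take $y\in\Phi^{-1}(O)$. In algebraic local coordinates $x$ at $y$, local equations for $O$ pull back to convergent series $g_i\in E\{x\}$, with $E/\mathbb Q_p$ finite.

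Regard $y$ as a complex point. The $g_i$ are also the Taylor series of the pullbacks under the complex period map, since both period maps solve the same formal Gauss–Manin equation.

By the monodromy hypothesis, $\check{\mathcal D}$ maps equivariantly onto a component of $\mathcal F_z$. So (F5) applies to the preimage of $O$. With the analytic Nullstellensatz, it gives a nonzero rational function $f$ on $Y_{\mathbb C}$, regular at $y$, that lies in $(g_i)\mathbb C[[x]]$.

Enlarge $E$ so that $f$ is defined over $E$. By linear algebra, $f\in(g_i)+(x)^e$ in $E\{x\}$ for every $e$. Krull's intersection theorem gives $f\in(g_i)E\{x\}$. Thus $f$ vanishes on $\Phi^{-1}(O)$ near $y$. By compactness $\Phi^{-1}(O)$ is not Zariski dense, a contradiction. ∎

## 4. Gradings defined by Frobenius

Let $H$ be the Zariski closure of the Galois image on the common semisimplification of the $H^w(X_y)$. It is reductive and acts on each $W_i$. Fix a maximal torus $T\subset H^\circ$.

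For $z\in\{v,\bar v\}$, the functor $D_z$ is a fibre functor on $\operatorname{Rep}(H)$. The coefficient field is algebraically closed, so $D_z$ is isomorphic to the forgetful functor. Such an isomorphism makes $\varphi$ an element of $H$.

By (F2) and (F3), the Zariski closure of the group generated by $\varphi^{ss}$ has dimension $\operatorname{rank}H$. Its identity component is therefore a maximal torus. We choose the isomorphism so that this torus is $T$. Then $T$ acts on the generalized $\alpha$-eigenspace of $\varphi$ through a single character $\lambda_z(\alpha)$.

An integer-valued function $\eta$ on the weights of $T$ grades each $W_i$. It also grades $D$: put the generalized $\alpha$-eigenspace in degree $\eta(\lambda_z(\alpha))$. We write $D^{\eta=j}$, $D^{\eta<j}$, and so on. These gradings have three properties:

- They do not depend on $y$.
- Every $\varphi$-stable subspace is graded, and every $\varphi$-equivariant map preserves the grading.
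- $\dim D_z(W_i)^{\eta=j}=\dim W_i^{\eta=j}$ at both places $z$.

**Lemma 2.** *There is a cocharacter $\mu_z$ of $T$ such that*
$$D'=F^jD'\oplus (D')^{\mu_z<j}\quad\text{for all }j, \tag{1}$$
*whenever $D'$ is $D_z(W_i)$ or $D_z(V_{y,i})$ with $y\in\Sigma$.*

*Proof.* The Hodge filtration on $D_z$ is an exact tensor filtration on $\operatorname{Rep}(H)$. So it is split by a cocharacter of $H^\circ$ [SR, IV.2], and defines a point of a flag variety of $H^\circ$.

The Weyl translates of the big cell cover this flag variety. Hence, for some cocharacter $\mu_z$ of $T$, the filtration on every $H$-representation $W$ is $g(W^{\mu_z\ge j})$, where $g\in H^\circ$ preserves each $W^{\mu_z<j}$. This proves (1) for the $W_i$. Both summands in (1) are exact functors, so (1) passes to extensions. ∎

On the weights of $T$, put
$$\mu=\mu_v,\qquad \nu=w-\mu_{\bar v}.$$
By (1), both $\mu$ and $\nu$ grade $\bigoplus W_i$ with pieces of dimensions $h^j$. By (1) and (F4) applied to $\det W_i$,
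$$\sum_j j\dim W_i^{\mu=j}=\sum_j j\dim W_i^{\nu=j}\quad\text{for each }i. \tag{2}$$

In case (S), both gradings of $D$ are self-dual: degree $j$ pairs only with degree $w-j$. Indeed, $\beta$ pairs the eigenvalue $\alpha$ with $p^w/\alpha$. Multiplicative relations among the eigenvalues hold on $T$, so $\lambda_z(\alpha)+\lambda_z(p^w/\alpha)$ is independent of $\alpha$. Paired degrees thus have a constant sum. This sum is twice the mean degree, which is $w$.

Hodge symmetry for Galois subrepresentations would say that $\mu$ and $\nu$ give the same graded dimensions on each $W_i$. We show that density of $\Sigma$ forces this up to a small error. Put
$$\delta_j(i)=\sum_{i'\le i}\left(\dim W_{i'}^{\mu\ge j}-\dim W_{i'}^{\nu\ge j}\right).$$
Let $\kappa=\sqrt N$ in case (L), and $\kappa=\sqrt{2N}+\frac12$ in case (S).

**Lemma 3.** *For all $i$ and $j$, we have $-(\ell-1)\kappa\le\delta_j(i)\le\kappa$.*

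*Proof.* Work at $v$, and suppose $\delta=\delta_j(i)>0$. The fixed subspace $C=D^{\nu<j}$ has dimension complementary to that of $F^j$.

Inside $D_v(V_{y,i})$, the intersection with $F_y^j$ has dimension $\sum_{i'\le i}\dim W_{i'}^{\mu\ge j}$. The intersection with $C$ has codimension $\sum_{i'\le i}\dim W_{i'}^{\nu\ge j}$. So every $F_y$ lies in
$$O=\{F:\dim(F^j\cap C)\ge\delta\}.$$

In case (L), this Schubert variety has codimension $\delta^2$. Lemma 1 gives $\delta\le\kappa$.

In case (S), let $\mathfrak g$ be the Lie algebra of the isometry group. The stabilizer of $C$ is parabolic, so it has finitely many orbits on $O$. The orbit of $F$ has codimension $\dim\mathfrak g/(\mathfrak g_C+\mathfrak g_F)$, where the subscripts denote stabilizers.

The spaces $I=F^j\cap C$ and $I'=(F^j+C)^\perp$ have the same dimension $e\ge\delta$. For $x\in I$ and $x'\in I'$, the functional $\xi\mapsto\beta(\xi x,x')$ vanishes on $\mathfrak g_C+\mathfrak g_F$. These functionals span the image of $I\otimes I'$ in $\mathfrak g^*$, which is $\operatorname{Sym}^2D$ or $\bigwedge^2D$. That image has dimension at least $e^2-\binom{e+1}2=\binom e2$. Lemma 1 gives $\binom\delta2<N$, so again $\delta\le\kappa$.

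Finally, $\sum_j\delta_j(i)=0$ by (2), and at most $\ell$ terms of this sum are nonzero. The lower bound follows. ∎

## 5. Proof of Theorem B

### 5.1 Coordinates on the flag variety

Work at $v$, and grade $D$ by $\mu$. Let $\mathcal F^\circ\subset\mathcal F_v$ be the open set of flags satisfying (1). It contains every $F_y$.

For $F\in\mathcal F^\circ$ and $e\in D^{\mu=j}$, let $u(e)$ be the unique element of $F^j\cap(e+D^{\mu<j})$. This defines a unipotent operator $u$ with $F^j=u(D^{\mu\ge j})$.

In case (S), $u$ is an isometry. To see this, take $e,e'$ of degrees $j,j'$. If $j+j'>w$, both $\beta(ue,ue')$ and $\beta(e,e')$ vanish. If $j+j'\le w$, they agree because the grading is self-dual.

Thus $F\mapsto x=\log u$ identifies $\mathcal F^\circ$ with a vector space $\mathfrak n$. In case (L), $\mathfrak n$ consists of all operators that strictly lower degree. In case (S), it consists of those that also lie in $\mathfrak g$.

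The definition of $u$ is functorial for filtered $\varphi$-modules satisfying (1). Hence the operator $x_y$ attached to $F_y$ preserves each $D_v(V_{y,i})$. On the $i$-th quotient it induces the operator attached to $D_v(W_i)$.

### 5.2 Passing to the top and bottom parts

In case (S), put $t=w+1-s$ and $b=a$. In both cases let
$$A=D^{\mu\ge s},\qquad B=D^{\mu<t}.$$
These have dimensions $a$ and $b$. Write $x_{QP}:P\to Q$ for the blocks of $x$.

In case (L), put $M=D^{s'\le\mu<s}$ and $M'=D^{t\le\mu<s'}$. Define
$$q:\mathfrak n\to\mathcal R=\operatorname{Hom}(A,B)^3,\qquad q(x)=(x_{BA},\ x_{BM}x_{MA},\ x_{BM'}x_{M'A}).$$

In case (S), put $M=D^{w/2<\mu<s}$. The form $\beta$ identifies $\operatorname{Hom}(A,B)$ with the bilinear forms on $A$. Let $\mathcal R_0$ be the subspace of symmetric forms if $w$ is odd, and of alternating forms if $w$ is even. Define
$$q:\mathfrak n\to\mathcal R=\mathcal R_0\oplus\operatorname{Hom}(A,B),\qquad q(x)=(x_{BA},\ x_{BM}x_{MA}).$$

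**Lemma 4.** *For every constructible $O\subset\mathcal R$, we have $\operatorname{codim}q^{-1}(O)\ge\operatorname{codim}O$.*

*Proof.* It suffices to show that every fibre of $q$ has codimension at least $\dim\mathcal R$.

The blocks occurring in $q$ can be prescribed independently. This is clear in case (L). In case (S), the map $x\mapsto\beta(x\,\cdot,\cdot)$ identifies $\mathfrak n$ with the symmetric or alternating forms supported on pairs of degrees with sum greater than $w$. The three blocks are the restrictions to $A\times A$, $A\times D^{t\le\mu<w/2}$ and $M\times A$, which are independent.

It remains to show that the fibres of composition,
$$\operatorname{Hom}(A,M)\times\operatorname{Hom}(M,B)\to\operatorname{Hom}(A,B),$$
have codimension at least $ab$ when $\dim M\ge a+b$. The maps $f:A\to M$ with kernel of dimension $e$ have codimension $e(\dim M-a+e)\ge eb$. Given such an $f$, prescribing $gf$ is either impossible or imposes $(a-e)b$ independent conditions on $g$. The total is at least $ab$. ∎

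### 5.3 The dimension count

Define sequences $\mathbf a,\mathbf b,\mathbf a',\mathbf b'$ by
$$a_i=\dim W_i^{\mu\ge s},\quad b_i=\dim W_i^{\mu<t},\quad a'_i=\dim W_i^{\nu\ge s},\quad b'_i=\dim W_i^{\nu<t}.$$
Their sums are $a,b,a,b$. For any two sequences put
$$Q(\mathbf x,\mathbf y)=\sum_{i<j}x_iy_j+\tfrac12\sum_i x_iy_i.$$

**Proposition 5.** *Let $Q$ be either $Q(\mathbf a,\mathbf b)$ or $Q(\mathbf b',\mathbf a')$. Then*
$$3Q-\tfrac12(a^2+b^2)<N\ \text{ in case (L)},\qquad \tfrac12(3Q-a^2-a)<N\ \text{ in case (S)}.$$

*Proof.* The flag $D_v(V_{y,i})$ induces flags on $A$ and $B$, with quotients $A_i$ and $B_i$ of dimensions $a_i$ and $b_i$. By §5.1, the maps making up $q(x_y)$ respect these flags. Their associated graded is independent of $y$ up to isomorphism.

Let $O\subset\mathcal R$ be the constructible set of tuples that admit flags with this associated graded. In case (S), we require the flags on $A$ and $B$ to be dual, and the graded isomorphisms to respect the duality. By §3, $O$ contains every $q(x_y)$. Lemmas 1 and 4 give $\operatorname{codim}O<N$. We now bound this codimension from below.

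*Case (L).* Fix the two flags. Respecting them imposes $3\sum_{i<j}a_ib_j$ linear conditions.

The diagonal blocks must lie in one orbit of $\prod_i \mathrm{GL}(A_i)\times\mathrm{GL}(B_i)$. The codimension of that orbit is nonnegative and at least $\sum_i(3a_ib_i-a_i^2-b_i^2)$. It is therefore at least half of this sum.

The flags move in a variety of dimension $\sum_{i<j}(a_ia_j+b_ib_j)$. Hence
$$\operatorname{codim}O\ge3\sum_{i<j}a_ib_j+\tfrac12\sum_i(3a_ib_i-a_i^2-b_i^2)-\sum_{i<j}(a_ia_j+b_ib_j).$$
The right side equals $3Q(\mathbf a,\mathbf b)-\frac12(a^2+b^2)$.

*Case (S).* The flag on $A$ determines the flag on $B$, and $b_i=a_{k+1-i}$. Fix the flag and split it. Both bilinear forms must vanish on $A_i\times A_j$ for $i+j\le k$. Their blocks with $i+j=k+1$ must lie in one orbit of $\prod_i\mathrm{GL}(A_i)$.

For the unrestricted form, these two sets of blocks have $\sum_{i<j}a_ib_j$ and $\sum_i a_ib_i$ entries. For the form in $\mathcal R_0$, the numbers of independent entries are at least half as large, apart from a total loss of at most $a/2$ on the matrix diagonal. The argument of case (L) gives
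$$\operatorname{codim}O\ge\tfrac32\sum_{i<j}a_ib_j+\tfrac12\sum_i\left(\tfrac32a_ib_i-a_i^2\right)-\sum_{i<j}a_ia_j-\tfrac a2.$$
The right side equals $\frac12(3Q(\mathbf a,\mathbf b)-a^2-a)$.

Now repeat §§5.1–5.3 at $\bar v$, using the grading $\mu_{\bar v}=w-\nu$. The top part is $D^{\nu<t}$, the bottom part is $D^{\nu\ge s}$, and the middle parts have the same dimensions as before. This gives the inequalities for $Q(\mathbf b',\mathbf a')$. ∎

### 5.4 Adding the two places

Since $Q(\mathbf a',\mathbf b)+Q(\mathbf b,\mathbf a')=ab$, we have
$$Q(\mathbf a,\mathbf b)+Q(\mathbf b',\mathbf a')=ab+Q(\mathbf a-\mathbf a',\mathbf b)+Q(\mathbf b'-\mathbf b,\mathbf a').$$
If $X_j$ denotes the $j$-th partial sum of $\mathbf x$, then $Q(\mathbf x,\mathbf y)=\frac12\sum_jy_j(X_{j-1}+X_j)$. The partial sums of $\mathbf a-\mathbf a'$ are the $\delta_s(i)$, and those of $\mathbf b'-\mathbf b$ are the $\delta_t(i)$. Lemma 3 gives
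$$Q(\mathbf a,\mathbf b)+Q(\mathbf b',\mathbf a')\ge ab-(\ell-1)(a+b)\kappa.$$

Add the two inequalities of Proposition 5. In case (L) we get
$$3ab-a^2-b^2-3(\ell-1)(a+b)\sqrt N<2N,$$
contrary to the hypothesis.

In case (S) we get
$$a\left(a-6(\ell-1)\kappa-2\right)<4N.$$
The hypotheses force $\ell\ge3$. So $a\ge13\sqrt{2N}$, and the second factor is at least $\sqrt{2N}+3\ell-4>\sqrt{2N}$. The product exceeds $26N$, a contradiction. This proves Theorem B. ∎

## 6. Proof of Theorem A

Put $m=n+2$ and $N=\binom{m+d-1}{d}$. Let $r_j=r_j(m)$ be the coefficient of $x^j$ in $(1+x+\dots+x^{d-2})^m$. This sequence is log-concave and symmetric about $m(d-2)/2$. By Griffiths's description in terms of the Jacobian ring,
$$h_{\rm prim}^{n-i,i}=r_{(i+1)d-m}.$$

### 6.1 Dimension at least three

The universal family is in case (S) by Beauville [Be], and $\ell\le m-2$. Put
$$\Theta=(6m-17)(\sqrt{2N}+1).$$
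It suffices to find $j\equiv-m\pmod d$ such that
$$\text{(i) } j+d<\tfrac12m(d-2),\qquad\text{(ii) } r_j\ge\Theta,\qquad\text{(iii) } r_{j+d}\ge3r_j.$$
Indeed, take $a=\sum_{i\ge0}r_{j-id}$. By (iii) and log-concavity, $a\le\frac32r_j$, so $r_{j+d}\ge2a$. By (i), the Hodge number $r_{j+d}$ has index greater than $n/2$. By (ii), $a\ge\Theta$. So Theorem B applies.

Counting the monomials divisible by some $x_i^{d-1}$ shows that (iii) follows from
$$\binom{j+d+m-1}{m-1}\Big/\binom{j+m}{m-1}\ge m+3. \tag{3}$$

**The cases $m=5,6$ with $d\ge18$.** Take $j=d-m$. Then (i) holds. The left side of (3) is $\prod_{i=0}^{m-2}\frac{2d-1-i}{d-i}\ge1.9^{m-1}$, so (iii) holds.

Here $r_j=\binom{d-1}{m-1}$. At $d=18$ this equals $2380$ for $m=5$ and $6188$ for $m=6$, while $\Theta$ is less than $1586$ and $4948$ respectively. Raising $d$ by one multiplies $r_j$ by $d/(d-m+1)$, and $N$ by the smaller factor $(d+m)/(d+1)$. So (ii) holds for all $d\ge18$.

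**The cases $m\ge7$.** Put $J=\max(d,5)$. Take the unique $j\equiv-m\pmod d$ in $[J,J+d-1]$.

*Condition (i).* If $m\le9$, then $d\ge9$ and $j=2d-m$, so (i) just says $m>6$. If $m\ge10$ and $d\ge5$, then $j+d\le3d-1<5(d-2)$. If $d=3$ or $4$, then $m\ge21$, and $j+d$ is at most $10$ or $12$ respectively. So (i) holds in every case.

*Condition (ii).* By unimodality $r_j\ge r_J$. We have $r_J=N-m^2$ for $d\ge5$, and $r_J\ge\binom m5$ for $d=3,4$. At the corners of the range:

| $(m,d)$ | $(7,9)$ | $(10,6)$ | $(15,5)$ | $(21,4)$ |
|---|---|---|---|---|
| lower bound for $r_J$ | 4956 | 4905 | 11403 | 20349 |
| upper bound for $\Theta$ | 2527 | 4346 | 11206 | 16000 |

Let $d\ge4$. Raising $m$ by one multiplies the lower bound for $r_J$ by at least $1+d/m$. It multiplies $\Theta$ by at most $(1+\frac1{m-3})\sqrt{1+d/m}$, which is at most $1+d/m$ for $m\ge7$.

For $d\ge5$, raising $d$ also preserves the inequality, because $(N-m^2)/(\sqrt{2N}+1)$ increases with $N$. The case $d=3$ follows from the case $d=4$, since $\Theta$ is smaller.

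*Condition (iii).* Suppose $m\le9$. The left side of (3) is $\prod_{i=0}^{m-2}\frac{3d-1-i}{2d-i}$. The factors with $i\ge2$ are at least $\frac32$. The pairs $i=0,4$ and $i=1,3$ each have product at least $\frac94$. So the whole product is at least $(\frac32)^{m-1}\ge m+3$.

Suppose $m\ge10$. By log-concavity, $r_{j+d}/r_j$ is nonincreasing in $j$. It is also nondecreasing in $m$, because
$$\frac{r_j(m+1)}{r_j(m)}=\sum_{i=0}^{d-2}\frac{r_{j-i}(m)}{r_j(m)}$$
is nondecreasing in $j$. So it suffices to check $j=J+d-1$ at the smallest relevant $m$, or at a smaller one.

For $d\ge8$ and $m=10$, the left side of (3) is $\prod_{i=1}^9\frac{3d-1+i}{2d+i}$. It increases with $d$, and at $d=8$ it equals $\binom{32}9/\binom{25}9>13$. For $d\le7$, inclusion–exclusion gives:

| $d$ | $m$ | $j$ | $r_j$ | $r_{j+d}$ |
|---|---|---|---|---|
| 3 | 21 | 7 | 116280 | 352716 |
| 4 | 13 | 8 | 52624 | 201643 |
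| 5 | 10 | 9 | 29050 | 112035 |
| 6 | 10 | 11 | 118360 | 693450 |
| 7 | 10 | 13 | 383470 | 2930455 |

In each row $r_{j+d}\ge3r_j$. This proves Theorem A for $n\ge3$.

### 6.2 Surfaces

Let $m=4$ and $d\ge50$. Let $Y$ be the $N$-dimensional space of nonsingular forms $f$ of degree $d$ in four variables. Enlarge $S$ so that $\mathcal O_{K,S}$ is a principal ideal domain with infinitely many units. A dense set of integral points of $U_{2,d}$ then lifts, after scaling by units, to a dense set of integral points of $Y$.

Over $Y$, consider the threefolds $x_4^d=f(x_0,\dots,x_3)$ with the automorphism $x_4\mapsto e^{2\pi i/d}x_4$. Put $c=\lfloor(d-1)/2\rfloor$. Let $\mathbb V\subset H^3$ be the eigenspace with eigenvalue $\zeta=e^{-2\pi ic/d}\ne\pm1$. The Jacobian ring gives
$$h^{3-i,i}(\mathbb V)=r_{c+id-4},\qquad 0\le i\le3.$$

**Monodromy.** We use the results of Carlson and Toledo [CT, §§5–7]. The meridians of the discriminant are conjugate and generate $\pi_1(Y)$. They act on $\mathbb V$ as complex reflections for the invariant Hermitian form, with nontrivial eigenvalue $-\zeta^{\pm1}\ne\pm1$.

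The roots of these reflections span $\mathbb V$. Indeed, their orthogonal complement consists of invariant vectors, while the loop $e^{i\theta}f$ acts by $\zeta^{\pm1}\ne1$.

The density theorem of [CT, §7] states that a subgroup of $\mathrm U(p,q)$ generated by such reflections, in a single spanning orbit of roots, is either finite or has Zariski-dense image in $\mathrm{PU}(p,q)$. The derivative of our period map is multiplication in the Jacobian ring, which is nonzero. So the monodromy is infinite, and we are in case (L).

**Hodge numbers.** Take $(s,s',t)=(3,2,1)$. Then $\ell=3$ and
$$a=\binom{c-1}3,\qquad b=\binom{d-c-1}3.$$
By symmetry and unimodality, both middle Hodge numbers are at least $r_{d-2}=\binom{d+1}3\ge a+b$. It remains to check
$$3ab-a^2-b^2\ge6(a+b)\sqrt N+2N. \tag{4}$$

| $d$ | $a$ | $b$ | $N$ | left side | upper bound for right side |
|---|---|---|---|---|---|
| 50 | 1771 | 2300 | 23426 | 3793459 | 3785496 |
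| 51 | 2024 | 2300 | 24804 | 4579024 | 4135788 |

Put $\theta=(b-a)/(a+b)\ge0$ and $\varepsilon=\sqrt N/(a+b)$. Then (4) reads
$$\tfrac14(1-5\theta^2)\ge6\varepsilon+2\varepsilon^2.$$
Replacing $d$ by $d+2$ multiplies $b$ by at least $1+6/(d-4)$, and multiplies $a$ by at least as much as $b$. It multiplies $\sqrt N$ by at most $1+3/(d+1)$. So neither $\theta$ nor $\varepsilon$ increases, and (4) holds for all $d\ge50$. This completes the proof of Theorem A. ∎

## 7. Proof of Corollary C

**(1)** Javanpeykar and Litt [JLi, Thm. 1.9] prove that if $U_{n,d}(\mathcal O_{K,S})$ is not dense for all $K$ and $S$, then $U_{n,d}(R)$ is not dense for any finitely generated regular domain $R$ of characteristic zero. Theorem A supplies the hypothesis. An arbitrary $R$ becomes regular after inverting one element.

**(2)** Let $\mathcal E$ be the Hodge locus of positive period dimension. For $n\ge3$, $d\ge5$ and $(n,d)\ne(4,5)$, it is a proper closed subvariety [BKU, Thm. 2.1]. We follow the argument of that paper.

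Let $Z\not\subset\mathcal E$ be a component of the Zariski closure of the integral points, and suppose its period map is not constant. Then $Z$ is Hodge generic. By André's theorem [A], its connected monodromy group is a nontrivial normal subgroup of the symplectic or special orthogonal group. It is therefore the whole group.

A resolution $Z'\to Z$ is proper, so after enlarging $S$ it has a dense set of integral points. Since $\dim Z'\le N$, this contradicts Theorem B and §6.1. Thus the period map is constant on $Z$. By infinitesimal Torelli, $Z$ lies in a single orbit.

**(3)** Put $n=\dim Z-1$ and $e=d^{n+1}L^{n+1}/(n+1)!$. For a smooth $X\in|dL|$, use $\Omega_X^{n-1}=T_X\otimes K_X$, the normal bundle sequence, Riemann–Roch and weak Lefschetz. As $d\to\infty$ they give
$$\dim|dL|\sim e,\qquad h^{n,0}_{\rm van}\sim e,\qquad h^{n-1,1}_{\rm van}\sim(2^{n+1}-n-2)\,e.$$

The monodromy on vanishing cohomology is absolutely irreducible, and is either finite or Zariski dense in the isometry group [D, §4.4]. If it were finite, the theorem of the fixed part would force a single Hodge type, which is not the case. Since $n\ge3$, Theorem B applies with $s=n$ for all large $d$. ∎
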